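\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ob}{\breve{\mathcal{O}}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\ul}[1]{{}^*{#1}}
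\newcommand{\rk}{\operatorname{rk}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\title[Nowhere density of Hecke orbits]{$p$-adic nowhere density of Hecke orbits on Harris--Taylor Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be one of the unitary Shimura varieties of signature $(n-1,1)$ studied by Harris and Taylor, viewed over $\Cp$ by means of a split place. We prove that the full adelic Hecke orbit of any subvariety of $X$ of positive codimension is nowhere dense in $X(\Cp)$. This settles the $p$-adic nowhere density conjecture for these varieties, in every dimension and on every Newton stratum. The proof studies isogenies of unbounded degree between formal modules, which become homomorphisms of universal covers once they are rescaled by suitable powers of Frobenius.
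\end{abstract}

\subjclass{11G18; 14L05; 14G22; 12J}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Fix a prime number $p$, and let $X$ be a Shimura variety for a group $G$, viewed over $\Cp$. The Hecke orbit of a closed subvariety $Z$ of $X$ is the union of the images of $Z(\Cp)$ under all the Hecke correspondences attached to $G(\mathbf{A}_f)$. For the archimedean topology, the Hecke orbit of a single point is already dense. A folklore conjecture, stated by Fu as conjecture 1.3 of \cite{F25}, predicts the opposite behavior for the $p$-adic topology.

\begin{conj}
If $\dim Z < \dim X$, the Hecke orbit of $Z$ is nowhere dense in $X(\Cp)$.
\end{conj}

For a point on a PEL variety with good reduction, this follows from the work of Maulik and Poonen \cite{MP12}, as explained in \cite{F25}. For subvarieties of positive dimension, Fu \cite{F26a} proved the conjecture for the projective unitary Shimura varieties that are uniformized by products of Drinfeld spaces. In that case, one has to move a quasi-compact analytic space by a group that acts properly. Fu showed in \cite{F26b} that quasi-compactness cannot be dropped: an analytic image of the open unit disc in $\mathbf{P}^2$ can have a dense orbit under $\operatorname{PGL}_3(\Qp)$. At a place of good reduction, images of open discs are unavoidable. Isogenies of large $p$-power degree bring points of $Z$ from near the boundary of a residue disc into a given small ball, and infinitely many residue discs can contribute.

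We consider the Shimura varieties of \cite{HT01}. Let $F$ be the compositum of a totally real field and of an imaginary quadratic field in which $p$ splits, and let $w$ be a place of $F$ above $p$. Let $B$ be a division algebra of dimension $n^2$ over its center $F$, split at $w$, and let $G$ be a group of unitary similitudes attached to $B$ as in \S I.7 of ibid. Its signature is $(n-1,1)$ at one infinite place, and it is definite at the others. If $U \subset G(\mathbf{A}_f)$ is a sufficiently small compact open subgroup, the variety $X_U$ is smooth and projective of dimension $n-1$ over $F$, and it parametrizes abelian varieties with an action of $B$. We view it over $\Cp$ through an embedding that induces $w$.

\begin{main}
Let $Z$ be a closed subvariety of $X_U$ over $\Cp$, of dimension $<n-1$. The points of $X_U(\Cp)$ whose abelian variety is $B$-linearly isogenous to that of a point of $Z(\Cp)$ form a nowhere dense set.

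In particular, the Hecke orbit of $Z$ is nowhere dense in $X_U(\Cp)$.
\end{main}

There is no restriction on $n$, on the level, on the ramification of $F_w$, or on the field of definition of $Z$. We do not prove the conjecture for other Shimura varieties; remark \ref{limits} explains where the signature is used.

The proof is by contradiction. If the Hecke orbit were dense in a ball, we could find points $z_s$ of this ball converging to a Berkovich point of maximal rational rank, each isogenous to a point $y_s$ of $Z$. The sequence $(y_s)$ is a point with values in an ultrapower of $\Cp$, and it defines a valuation of higher rank on a deformation ring. We examine this valuation one archimedean class at a time. In each class, the isogenies give a homomorphism of universal covers, and the classification of vector bundles on the Fargues--Fontaine curve bounds the rational rank from below. Added together, these bounds force equality in Abhyankar's inequality, and this prevents the $y_s$ from satisfying an equation of $Z$.

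Ultraproducts were applied to problems of $p$-adic proximity by Scanlon \cite{S98}, and the use of large powers of Frobenius to separate scales goes back to Chai \cite{C08}. In prop \ref{rescale}, we read off from the growth of a series the power of Frobenius through which it factors; this is a variant of an argument of Berger and Rozensztajn (\S 2.1 of \cite{BR22}).

\section{Abhyankar points}
\label{secabh}

In this section, we define Abhyankar points of a polydisc with values in an ultrapower of $\Cp$, and we show that they satisfy no equation taken from certain families.

Let $K$ be a finite extension of $\Qp$, with ring of integers $\OO$, uniformizer $\pi$ and residue field $\Fq$. We write $C=\Cp$, and normalize its valuation $v$ by $v(\pi)=1$. Let $\mm$ be the maximal ideal of $\OO_C$, let $k=\OO_C/\mm$, and let $\Ob \subset \OO_C$ be the completion of the maximal unramified extension of $\OO$. The tilt of $C$ is $C^\flat$, and $\mm^\flat$ is the maximal ideal of $\OO_{C^\flat}$. We identify $\OO_{C^\flat}/\pi^\flat$ with $\OO_C/\pi$ by $x \mapsto x^\sharp$.

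\subsection{Ultrapowers}

Fix a nonprincipal ultrafilter on $\NN$. The words ``for almost all $s$'' refer to it. If $\Sigma$ is a set, let $\ul{\Sigma}$ be the set of sequences $(a_s)$ of elements of $\Sigma$, modulo equality for almost all $s$. Constructions on such sequences are performed index by index. An element $\gamma \in \ul{\QQ}$ is finite if $|\gamma| \leq M$ for some $M \in \NN$. It then has a limit $\st(\gamma) \in \mathbf{R}$, and it is infinitesimal if $\st(\gamma)=0$. Since $\OO$ is compact, we also have a limit map $\st : \ul{\OO} \to \OO$.

For $\gamma \in \ul{\QQ}$ with $0<\gamma \leq 1$, let
\[ L_\gamma = \frac{\{ a \in \ul{C} : v(a) \geq -M\gamma \text{ for some } M \in \NN \}}{\{ a \in \ul{C} : v(a) \geq M\gamma \text{ for all } M \in \NN \}}. \]
This is the residue field of a coarsening of $v$, so it is algebraically closed. It has a real valuation $v_\gamma(a) = \st(v(a)/\gamma)$, for which it is complete because ultrapowers are countably saturated. Its ring of integers $\OO_\gamma$ is a $\ul{\OO_C}$-algebra. If $\gamma$ is infinitesimal, $L_\gamma$ has characteristic $p$.

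We define $L^\flat_\gamma$ in the same way, starting from $C^\flat$. Take $\varpi \in \ul{\OO_C}$ dividing $\pi$, with $0<v_\gamma(\varpi)<\infty$. The ring $\OO_\gamma/\varpi$ is obtained from $\ul{\OO_C}/\varpi$ by inverting the elements $a$ such that $v_\gamma(a)=0$. The same description holds for $L^\flat_\gamma$, which is therefore the tilt of $L_\gamma$. We write $L=L_1$ and $L^\flat=L^\flat_1$, and we denote by $\bar x$ the image in $L^\flat$ of $x \in \ul{\OO_{C^\flat}}$.

If $E$ is a valued field, let $\rk(E)$ be the dimension of the $\QQ$-vector space spanned by its value group. It is unchanged by algebraic extensions and, for real valuations, by completion. It increases by at most one when one element is adjoined.

Besides $v_1$, the field $L$ carries the finer valuation $v$, whose values are the finite elements of $\ul{\QQ}$. If $\KK$ is a subfield of $L$, then $\rk(\KK)$ refers to $v$. Let $\KK_\gamma \subset L_\gamma$ be the image of $\{a \in \KK : v(a) \geq -M\gamma \text{ for some } M \in \NN\}$, with the valuation $v_\gamma$. Its value group is the subquotient of $v(\KK^\times)$ attached to the archimedean class of $\gamma$. Hence if $\gamma$ runs through a finite set of elements with distinct archimedean classes, then
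\begin{equation}
\label{addrk}
\rk(\KK) \geq \sum\nolimits_\gamma \rk(\KK_\gamma).
\end{equation}

\subsection{Nonvanishing at Abhyankar points}

We recall Abhyankar's inequality (theorem 1 of \cite{A56}). If a valuation on the fraction field of a noetherian local domain $R$ dominates $R$, then its rational rank plus the transcendence degree of its residue field over that of $R$ is at most $\dim R$.

Let $T=(T_1,\dots,T_d)$. A point $t \in (\ul{\mm})^d$ gives an evaluation map $\OO_C\dcroc{T} \to \ul{\OO_C} \to L$.

\begin{defi}
We say that $t \in (\ul{\mm})^d$ is an Abhyankar point if the subfield $\KK$ of $L$ generated by the image of $\Ob\dcroc{T}$ satisfies $\rk(\KK) \geq d+1$.
\end{defi}

Below, $\OO'$ denotes the ring of integers of a finite extension of $\Ob[1/\pi]$ in $C$.

\begin{lemm}
\label{abhfin}
If $t$ is an Abhyankar point, then $\OO'\dcroc{T} \to L$ is injective, and the valuation that $v$ induces on the fraction field of $\OO'\dcroc{T}$ has residue field $k$.
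\end{lemm}

\begin{proof}
The ring $\OO'\dcroc{T}$ is a domain of dimension $d+1$, and its image is dominated by $v$. Apply Abhyankar's inequality to this image.
\end{proof}

If $W$ is a $\pi$-adically complete flat $\Ob$-algebra, let $\MM_d(W)$ be the $\pi$-adic completion of $\OO_C \otimes_{\Ob} W\dcroc{T}$. It is a $\pi$-torsion free subring of $(\OO_C \widehat{\otimes} W)\dcroc{T}$. Modulo any given power of $\pi$, each of its elements belongs to $(\OO' \otimes W)\dcroc{T}$ for some $\OO'$.

\begin{lemm}
\label{abhcp}
If $t$ is an Abhyankar point, then $\MM_d(\Ob) \to L$ is injective.
\end{lemm}

\begin{proof}
Let $\Phi \neq 0$ be in the kernel. Its Gauss norm is attained, so after dividing by a constant we can assume that its image in $k\dcroc{T}$ is nonzero. After a linear change of variables over $\Ob$, this image is regular in $T_d$. Let $T'=(T_1,\dots,T_{d-1})$. For $M \geq 1$, choose $\Phi_M \in \OO'_M\dcroc{T}$ congruent to $\Phi$ modulo $\pi^M$, where the rings $\OO'_M$ increase with $M$.

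Take $g \in \Ob\dcroc{T}$. By Weierstrass division, $\OO'_M\dcroc{T}/\Phi_M$ is a free $\OO'_M\dcroc{T'}$-module of finite rank independent of $M$. The characteristic polynomials $\chi_M$ of $g$ on these modules satisfy $\chi_{M+1} \equiv \chi_M \bmod \pi^M$. They converge to a monic polynomial $\chi$ over $\MM_{d-1}(\Ob)$. Since $\Phi_M$ divides $\chi_M(g)$, we have $v(\chi(g)(t)) \geq M$ for all $M$. The image of $g$ in $L$ is therefore algebraic over the field $\KK'$ generated by the image of $\MM_{d-1}(\Ob)$, so that $\rk(\KK') \geq d+1$.

On the other hand, each nonzero element of the image of $\MM_{d-1}(\Ob)$ has the same valuation as an element of the image of some $\OO'\dcroc{T'}$. Abhyankar's inequality gives $\rk(\KK') \leq d$, a contradiction.
\end{proof}

\subsection{Families of equations}
\label{secfam}

Let $A$ be a perfect integral $k$-algebra, and let $W=W_{\OO}(A)$ be its ring of ramified Witt vectors. A sequence $\xi=(\xi_s)$ of maps of $k$-algebras $A \to k$ is \emph{generic} if, for every nonzero $a \in A$, we have $\xi_s(a) \neq 0$ for almost all $s$. Each $\xi_s$ induces maps $W \to \Ob$ and $\MM_d(W) \to \MM_d(\Ob)$. For $\Phi \in \MM_d(W)$, let $\Phi(\xi,t) \in \ul{\OO_C}$ be the sequence of the $\xi_s(\Phi)(t_s)$.

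\begin{prop}
\label{abhfam}
If $\xi$ is generic, $t$ is an Abhyankar point, and $\Phi \in \MM_d(W)$ is nonzero, then $v(\Phi(\xi,t))$ is finite.
\end{prop}

\begin{proof}
Let $(a_\beta)$ be a family in $W$ that lifts a $k$-basis of $A$. Expanding the coefficients of $\Phi$ in this topological basis, we write $\Phi = \sum_\beta a_\beta \Phi_\beta$ with $\Phi_\beta \in \MM_d(\Ob)$.

Assume first that $\Phi \in (\OO' \otimes W)\dcroc{T}$. We claim that
\begin{equation}
\label{minval}
v(\Phi(\xi,t)) = \min\nolimits_\beta v(\Phi_\beta(t)).
\end{equation}
The $\Phi_\beta$ tend to $0$ in $\OO'\dcroc{T}$ for the topology of its maximal ideal $\mathfrak{n}$. The ideal $I$ that they generate is finitely generated, so the minimum $\gamma$ in \eqref{minval} is attained, say by $\Phi_0$. Let $J$ be the ideal of those $g \in \OO'\dcroc{T}$ such that $v(g(t))>\gamma$. It contains $\mathfrak{n}I$, so by the Artin--Rees lemma it contains all but finitely many $\Phi_\beta$. By lemma \ref{abhfin}, we can write $\Phi_\beta = c_\beta \Phi_0 + \Phi'_\beta$ with $\Phi'_\beta \in J$ and $c_\beta \in \Ob$, where $c_0=1$ and only finitely many $c_\beta$ are nonzero. Thus
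\[ \Phi = a\Phi_0 + \sum\nolimits_\beta a_\beta \Phi'_\beta, \quad \text{where } a=\sum\nolimits_\beta c_\beta a_\beta \notin \pi W. \]
As $\xi$ is generic, $\xi_s(a)$ is a unit for almost all $s$, and the first term has valuation $\gamma$ at $(\xi,t)$. If $g_1,\dots,g_r$ generate $J$, the second term has valuation at least $\min_l v(g_l(t_s))$ at $(\xi_s,t_s)$ for every $s$. Its valuation at $(\xi,t)$ is therefore $>\gamma$, which proves \eqref{minval}.

In general, choose $\beta$ such that $\Phi_\beta \neq 0$. By lemma \ref{abhcp}, there is an $M \in \NN$ such that $v(\Phi_\beta(t))<M$. Applying \eqref{minval} to an approximation of $\Phi$ modulo $\pi^M$, we get $v(\Phi(\xi,t))<M$.
\end{proof}

We also need equations that depend analytically on parameters in $\OO$. Let $Y=(Y_1,\dots,Y_e)$, and let $\MM_d(W)\langle Y \rangle$ be the ring of series in $Y$ whose coefficients tend to $0$ $\pi$-adically.

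\begin{coro}
\label{abhpar}
Let $\xi$ be generic and let $t$ be an Abhyankar point. Take $\Psi \in \MM_d(W)\langle Y \rangle$ and $Q \in (\ul{\OO})^e$. If $\Psi(Q_s) \neq 0$ in $\MM_d(W)$ for almost all $s$, then $\Psi(Q_s)(\xi_s,t_s) \neq 0$ for almost all $s$.
\end{coro}

\begin{proof}
The $\OO$-module $\MM_d(W)$ is complete and torsion free, so it has a topological basis $(m_\beta)$. Write $\Psi=\sum_\beta m_\beta c_\beta$, where the $c_\beta$ tend to $0$ in the noetherian ring $\OO\langle Y \rangle$. The ideal that they generate is generated by finitely many of them, say $c_1,\dots,c_r$. By the Artin--Rees lemma, $c_\beta = \sum_l b_{\beta l} c_l$ with $b_{\beta l} \to 0$. Hence $\Psi = \sum_l c_l \Psi_l$, where $\Psi_l = \sum_\beta m_\beta b_{\beta l} \in \MM_d(W)\langle Y \rangle$.

Let $n_s = \min_l v(c_l(Q_s))$, which is an integer for almost all $s$. Since $\OO$ is compact, $Q_s$ and $\pi^{-n_s}c_l(Q_s)$ converge along the ultrafilter. Therefore $\pi^{-n_s}\Psi(Q_s)$ converges $\pi$-adically to some $\Phi \in \MM_d(W)$. One of the coordinates of $\Phi$ along $m_1,\dots,m_r$ is a unit, so $\Phi \neq 0$. If $\Psi(Q_s)(\xi_s,t_s)$ vanished for almost all $s$, then $v(\Phi(\xi,t))$ would not be finite, contrary to prop \ref{abhfam}.
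\end{proof}

\section{Formal modules and their universal covers}
\label{secform}

All formal $\OO$-modules are of dimension one. For $m \geq 1$, let $H_m$ be the formal $\OO$-module law over $\Fq$ with $[\pi](X)=X^{q^m}$. A formal $\OO$-module of exact height $m$ over a strictly henselian $\Fq$-algebra is isomorphic to $H_m$, as the scheme of isomorphisms is a limit of finite \'etale covers.

Let $E$ be a complete algebraically closed nontrivially valued extension of $K$ or of $\Fq$, and let $\FF$ be a formal $\OO$-module over $\OO_E$ whose reduction has finite height. Its universal cover $\widetilde{\FF}(\OO_E) = \varprojlim_{[\pi]} \FF(\mm_E)$ is a $K$-vector space. It depends only on $\FF$ modulo $\varpi$, functorially, for any nonzero $\varpi \in \mm_E$ dividing $\pi$ (\S 3.1 of \cite{SW13}). An isomorphism $\FF \simeq H_m$ modulo $\varpi$ identifies it with $H_m(\mm_{E^\flat})$.

\subsection{Deformations and isogenies}
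\label{secdef}

Fix $h \geq 1$ and $f \geq 0$, and let $n=h+f$ and $H=H_h$. Let $\HH$ be a universal lift of the law $H$ to $R^0=\Ob\dcroc{u_1,\dots,u_{h-1}}$. The deformation ring of the Barsotti--Tate $\OO$-module $\GG_0 = H[\pi^\infty] \times (K/\OO)^f$ over $k$ is $R=R^0\dcroc{S_1,\dots,S_f}$. Here $S_j$, viewed as a point of $\HH$, is the class of the extension of the $j$th copy of $K/\OO$ (\S 4 of \cite{D74}). The group $\GL_f(\OO)$ acts on $R$ by linear substitutions in the $S_j$, for the law $\HH$.

Let $\DD=\mm^{n-1}$ be the set of continuous $\Ob$-algebra maps $R \to \OO_C$. A point $z \in \DD$ gives a formal module $\HH_z$ and a Barsotti--Tate module $\GG_z$ over $\OO_C$. The universal cover of $\HH_z$ is $H(\mm^\flat)$, on which $\pi$ acts by $x \mapsto x^{q^h}$. The projection
\[ P_z : H(\mm^\flat) \to \HH_z(\mm), \qquad P_z(x) = \lim_{i \to \infty} [\pi^i]_{\HH_z}\big((x^{q^{-hi}})^\sharp\big), \]
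is $\OO$-linear and surjective. Its kernel is the Tate module of $\HH_z$, which is free of rank $h$, and
\begin{equation}
\label{sharp}
P_z(x) \equiv x^\sharp \bmod (\pi,u_1(z),\dots,u_{h-1}(z)).
\end{equation}
A \emph{frame} of $z$ is a family $x_1,\dots,x_n \in H(\mm^\flat)$ such that $x_1,\dots,x_h$ is a basis of $\ker P_z$ and $P_z(x_{h+j})=S_j(z)$ for $1 \leq j \leq f$.

\begin{defi}
\label{defisog}
We say that $y \in \DD$ is isogenous to $z \in \DD$ if there is an $\OO$-linear isogeny $\GG_z \to \GG_y$ which, modulo some nonzero $\varpi \in \mm$, is the base change of an isogeny between the special fibers over $k$.
\end{defi}

\begin{lemm}
\label{isog}
Let $x_1,\dots,x_n$ be a $K$-linearly independent frame of $z$, and let $V=\sum_{i \leq h} Kx_i$. If $y$ is isogenous to $z$, there is an isogeny $\psi : \HH_z \to \HH_y$ such that $P=\psi \circ P_z$ has the following properties.
\begin{enumerate}
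\item The kernel of $P$ is a lattice in $V$.
\item We have $S_j(y)=P(\sigma_j)$, where $\sigma_1,\dots,\sigma_f \in \sum_{i \leq n} Kx_i$ are linearly independent modulo $V$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\psi$ and $(a_{lj})$ be the isogenies induced on the connected and \'etale parts. The map $P$ is surjective, and (1) is clear. The isogeny $\GG_z \to \GG_y$ respects the splittings modulo $\varpi$, so the extension classes satisfy $\psi(S_j(z)) = \sum_l [a_{lj}](S_l(y))$ in $\HH_y(\mm)$. If $\sigma_l$ is a preimage of $S_l(y)$ by $P$, we get $x_{h+j} \equiv \sum_l a_{lj}\sigma_l \bmod V$. As $(a_{lj}) \in \GL_f(K)$, this gives (2).
\end{proof}

\subsection{Homomorphisms of universal covers}

If $E$ is a complete algebraically closed nontrivially valued extension of $\Fq$, let $\mathsf{X}_E$ be the Fargues--Fontaine curve attached to $K$ and $E$. We use the following facts.

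Every vector bundle on $\mathsf{X}_E$ is a direct sum of the stable bundles $\mathsf{O}(\lambda)$, $\lambda \in \QQ$. We have $H^0(\mathsf{O})=K$ and $H^1(\mathsf{O})=0$, and $\operatorname{End}(\mathsf{O}(\lambda))$ is a division algebra that does not depend on $E$ (\S 8.2 of \cite{FF18}). Moreover, there is a functor from Barsotti--Tate $\OO$-modules over $\OO_E/\varpi$ to vector bundles on $\mathsf{X}_E$, compatible with extensions of $E$. It sends $H_m$ to $\mathsf{O}(1/m)$, and its composition with $H^0$ is the universal cover (\S 5.1 of \cite{SW13} and \S 4.4 of \cite{FF18}).

\begin{prop}
\label{bundles}
Let $E'$ be a field as above, let $1 \leq m \leq h$, and let $\theta : H_h(\mm_{E'}) \to H_m(\mm_{E'})$ be induced by a homomorphism $H_h \to H_m$ over $\OO_{E'}/\varpi$. Assume that $\theta \neq 0$, and that $\ker\theta$ contains $K$-linearly independent elements $\delta_1,\dots,\delta_{h-m}$.
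\begin{enumerate}
\item The $\delta_i$ span $\ker\theta$.
\item Let $E$ be a closed, algebraically closed and nontrivially valued subfield of $E'$ that contains the $\delta_i$. If $\theta(x) \in E$, then $x \in E$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be as in (2), for instance $E=E'$. The $\delta_i$ give a map $\mathsf{O}^{h-m} \to \mathsf{O}(1/h)$ on $\mathsf{X}_E$. Let $\mathsf{V}$ be the saturation of its image. It is generically generated by global sections, so $\deg \mathsf{V} \geq 0$. Its rank is at most $h-m<h$, so by stability of $\mathsf{O}(1/h)$ all its subbundles have degree $\leq 0$. Hence $\mathsf{V}$ is semistable of slope $0$, and thus trivial. Since $H^0(\mathsf{V})$ contains the $\delta_i$, we have $\mathsf{V}=\mathsf{O}^{h-m}$. The quotient $\mathsf{O}(1/h)/\mathsf{V}$ has rank $m$, degree $1$ and positive slopes, so it is isomorphic to $\mathsf{O}(1/m)$. We obtain an exact sequence
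\[ 0 \to \mathsf{O}^{h-m} \to \mathsf{O}(1/h) \xrightarrow{\ \theta_0\ } \mathsf{O}(1/m) \to 0 \]
on $\mathsf{X}_E$. On $\mathsf{X}_{E'}$, the map of bundles that induces $\theta$ kills $\mathsf{V}$. It is therefore the composition of $\theta_0$ with a nonzero endomorphism of $\mathsf{O}(1/m)$, and this endomorphism is invertible and defined on $\mathsf{X}_E$. Taking global sections on $\mathsf{X}_{E'}$ gives (1). Taking them on $\mathsf{X}_E$ shows that $\theta$ maps $H_h(\mm_E)$ onto $H_m(\mm_E)$, which together with (1) gives (2).
\end{proof}

\subsection{Generic points}

We say that $z \in \ul{\DD}$ is \emph{generic} if its coordinates have valuation $\geq \eps$ for some $\eps \in \QQ$ with $0<\eps \leq 1$, and if the field that they generate over $K$ in $L$ has rational rank $n$ for $v_1$.

We use the following theorem of Weinstein (\S\S 2.7--2.9 of \cite{W16}). Let $K_\infty$ be the completed maximal abelian extension of $K$, and let $R^0_\infty$ be the completed union of the deformation rings of $H$ with Drinfeld level structures. Then $R^0_\infty$ is a perfectoid $\OO_{K_\infty}$-algebra, whose tilt is $k\dcroc{X_1^{1/q^\infty},\dots,X_h^{1/q^\infty}}$. Here $X_1,\dots,X_h$ is the universal basis of the Tate module, viewed in the universal cover of $H$.

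\begin{prop}
\label{generic}
Let $z \in \ul{\DD}$ be generic, with frame $x_1,\dots,x_n \in \ul{\mm^\flat}$. We have $v(x_i) \geq \eps$, and the $\bar x_i \in H(\mm_{L^\flat})$ are $K$-linearly independent. Any $r$ linearly independent elements of $\sum_i K\bar x_i$ generate a subfield of $L^\flat$ of rational rank at least $r$.
\end{prop}

\begin{proof}
The bound on $v(x_i)$ follows from \eqref{sharp}. Let $E \subset L^\flat$ be the completed algebraic closure of $k(\bar x_1,\dots,\bar x_n)$. Through the map $\ul{\OO_C} \to \OO_L$, the point $z$ and the level structures given by $x_1,\dots,x_h$ define a map $R^0_\infty \to \OO_L$, continuous for $v_1$. Its tilt sends $X_i$ to $\bar x_i$, so it has values in $E$. Hence $E$ contains $K_\infty^\flat$, and its untilt $E^\sharp \subset L$ contains the image of $R^0_\infty$, in particular the $u_i(z)$. The formula for $P_z$ converges at a rate that depends only on $\eps$, so it remains valid in $L$, and shows that $S_j(z) \in E^\sharp$. Since $E$ and $E^\sharp$ have the same value group, $\rk(E) \geq n$.

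Let $n' \leq n$ be the dimension of $\sum_i K\bar x_i$. Take $r$ linearly independent elements of this space, generating a field $E_1$, and complete them to a basis. The operations of $H(\mm_{L^\flat})$ are given by power series over $\Fq$ and $q$th roots, so $E$ is the completed algebraic closure of the field generated by this basis. Thus $n \leq \rk(E_1)+n'-r$. Taking $r=0$ gives $n'=n$, and then $\rk(E_1) \geq r$ in general.
\end{proof}

If $c_1,\dots,c_n \in \ul{\OO}$, the image of $\sum c_i x_i$ in $H(\mm_{L^\flat})$ is $\sum \st(c_i)\bar x_i$. In particular, the frame of $z_s$ is $K$-linearly independent for almost all $s$.

\section{Isogenies of unbounded degree}
\label{seciso}

Throughout this section, $z \in \ul{\DD}$ is a generic point with frame $x_1,\dots,x_n$, and $y \in \ul{\DD}$ is such that $y_s$ is isogenous to $z_s$ for almost all $s$. We show that $y$ can be expressed in terms of an Abhyankar point. Let $P$ and $\sigma_1,\dots,\sigma_f$ be given by lemma \ref{isog}. If $N,N' \in \ul{\ZZ}$, we write $N \sim N'$ when $N'-N \in \ZZ$, and $N \ll N'$ when $N'-N$ is larger than every integer.

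\subsection{Rescaling by Frobenius}

Let $\mathbf{B} = \{ x \in \ul{\mm^\flat} : v(x) \geq 1\}$, so that $\pi^N\mathbf{B} = \{ v \geq q^{hN} \}$. A nonzero series $\sum_{i \geq 1} a_i X^i$ over $\OO_C$ maps the disc $\{v \geq r\}$ onto the disc $\{ v \geq \min_i (v(a_i)+ir)\}$. By \eqref{sharp}, $P_z$ maps $\{v \geq r\}$ onto $\{v \geq r\}$ when $r \leq \eps$. It follows that for every $N \in \ul{\ZZ}$, there is a positive $\gamma_N \in \ul{\QQ}$ such that
\[ P(\pi^N\mathbf{B}) = \{ a \in \ul{\OO_C} : v(a) \geq \gamma_N \}. \]
In the series $[\pi]_{\HH_y}$, the coefficients of degree $<q$ are divisible by $\pi$ and the coefficient of degree $q^h$ is a unit. Therefore
\begin{equation}
\label{growth}
\min(2\gamma_N,\gamma_N+1) \leq \gamma_{N+1} \leq q^h\gamma_N.
\end{equation}
We replace $P$ by $P \circ \pi^{N}$ and $\sigma_j$ by $\pi^{-N}\sigma_j$, for a suitable $N \in \ul{\ZZ}$, so as to have $\gamma_0 \leq 1/2 < \gamma_1$. Properties (1) and (2) of lemma \ref{isog} still hold, and $P \circ \pi^M$ is the composition of $P_z$ with an isogeny for all large enough $M \in \ul{\NN}$. By \eqref{growth}, $\gamma_0$ is not infinitesimal and $\gamma_N > N-1$ for $N \geq 2$. Moreover, if $N,N' \leq 0$, then $\gamma_N$ and $\gamma_{N'}$ have the same archimedean class if and only if $N \sim N'$.

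\begin{prop}
\label{rescale}
Let $N \leq 0$ and $\gamma=\gamma_N$, and let $\varpi \in \ul{\OO_C}$ have valuation $2\gamma$. Let $\FF$ be the base change of the law $\HH$ by the map $R^0 \to \ul{\OO_C} \to \OO_\gamma$ given by $y$.

There is an $\Fq$-linear isomorphism of fields $\phi : L^\flat \to L^\flat_\gamma$, which multiplies valuations by a positive constant, and a homomorphism $\alpha : H \to \FF$ over $\OO_\gamma/\varpi$, such that
\[ P(\pi^N x) = \alpha(\phi(\bar x)) \quad \text{in } \OO_\gamma/\varpi \]
for all $x \in \ul{\mm^\flat}$ whose valuation is not infinitesimal.
\end{prop}

\begin{proof}
Let $M \in \ul{\NN}$ and $r=q^{-hM}$. We take $M$ so large that $r/\gamma$ is infinitesimal and that $P \circ \pi^{N+M} = \psi \circ P_z$ for an isogeny $\psi=\sum_i a_i X^i$, where $i$ runs through $\ul{\NN}$. Let $g(\rho) = \min_i(v(a_i)+i\rho)$. Since $q^{2h}r \leq \eps$, we have
\[ g(r)=\gamma \quad\text{and}\quad g(q^{2h}r) = \gamma_{N+2} \geq 4\gamma, \]
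where the inequality comes from \eqref{growth} and $\gamma \leq 1/2$. In particular, $\psi \not\equiv 0 \bmod \varpi$.

Over an $\Fq$-algebra, a homomorphism of formal $\OO$-modules with zero linear term factors through the $q$-Frobenius. As $\varpi$ divides $\pi$, we can write $\psi(X) \equiv \psi_1(X^{q^e}) \bmod \varpi$, where $e \in \ul{\NN}$ and $v(a_{q^e})<2\gamma$. An index $i$ at which $g(r)$ is attained satisfies $v(a_i)<\gamma$ and $ir \leq \gamma$. It is thus a multiple of $q^e$, and $q^e r \leq \gamma$. In the other direction, $4\gamma \leq g(q^{2h}r) \leq 2\gamma+q^{e+2h}r$. Hence
\[ 2q^{-2h}\gamma \leq q^e r \leq \gamma. \]
It follows that the automorphism $x \mapsto x^{q^e r}$ of $\ul{C^\flat}$ induces an isomorphism $\phi : L^\flat \to L^\flat_\gamma$. It also follows that $q^e$ is not finite, so that $q^e\eps \geq 1$. The $q^e$-Frobenius twist of $\HH_z$ modulo $\varpi$ is then equal to $H$, and $\psi_1$ is a homomorphism $H \to \HH_y$ modulo $\varpi$. By \eqref{sharp},
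\[ P(\pi^N x) = \psi(P_z(x^r)) \equiv \psi_1\big((x^{q^e r})^\sharp\big) \bmod \varpi. \]
Let $\alpha \in (\OO_\gamma/\varpi)\dcroc{X}$ be the sum of the terms of $\psi_1$ whose degree is in $\NN$. It is a homomorphism $H \to \FF$, since this can be checked degree by degree. If $v(x)$ is not infinitesimal, there is an $i_0 \in \NN$ such that $i_0 q^e r \cdot v(x) \geq 2\gamma$. The terms of $\psi_1$ of degree $\geq i_0$ then do not contribute to the last congruence, which is the required formula.
\end{proof}

\subsection{The rational rank at one scale}

By the theory of elementary divisors, there is an $\ul{\OO}$-basis $e_1,\dots,e_h$ of $\bigoplus_{i \leq h} \ul{\OO}x_i$, and there are $N_1,\dots,N_h \in \ul{\ZZ}$, such that
\[ \ker P = \bigoplus\nolimits_{i \leq h} \ul{\OO} \cdot \pi^{N_i} e_i. \]
Let $e_i=x_i$ for $i>h$, and let $\Lambda = \bigoplus_{i \leq n} \ul{\OO}e_i$. The $\bar e_i$ form a basis of $\sum_i K\bar x_i$. Fix $c \in \NN$ such that $\Lambda \subset \pi^{-c}\mathbf{B}$.

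The points $P(\pi^{N_i-1}e_i)$, $i \leq h$, form an $\Fq$-basis of the $\pi$-torsion of $\HH_y$. Nonzero $\pi$-torsion points have valuation at most $1$, so that
\begin{equation}
\label{tors}
\gamma_{N_i-1-c} \leq v(P(\pi^{N_i-1}e_i)) \leq 1.
\end{equation}
In particular $N_i \leq c+2$, so either $N_i \sim 0$ or $N_i \ll 0$. For $N \leq 0$, let $\Delta_N$ be the $K$-span of the $\bar e_i$ such that $i \leq h$ and $N_i \ll N$.

\begin{prop}
\label{onescale}
Let $N \leq 0$, and let $\KK$ be a subfield of $L$ that contains the values at $y$ of the elements of $R^0$. Let $b_1,\dots,b_r \in \Lambda$ be such that the $\bar b_l$ are linearly independent modulo $\Delta_N$. If the images of the $P(\pi^N b_l)$ in $L$ belong to $\KK$, then $\rk(\KK_{\gamma_N}) \geq r$.
\end{prop}

\begin{proof}
We can assume that $r \geq 1$, and we use the notation of prop \ref{rescale}. Let $m \leq h$ be the height of the reduction of $\FF$. Let $\theta : H(\mm_{L^\flat_\gamma}) \to \widetilde{\FF}(\OO_\gamma)$ be the map induced by $\alpha$. Elements of $\widetilde{\FF}(\OO_\gamma)$ are determined by their reduction modulo $\varpi$, so prop \ref{rescale} gives
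\[ \theta(\phi(\bar x)) = \big(P(\pi^{N-j}x)\big)_{j \in \NN} \]
whenever $v(x)$ is not infinitesimal. We have $\theta \neq 0$ since $P(\pi^N\mathbf{B})=\{v \geq \gamma\}$, and the formula shows that $\phi(\Delta_N) \subset \ker\theta$.

If $i \leq h$ and we do not have $N_i \ll N$, then $v_\gamma(P(\pi^{N_i-1}e_i))>0$ by \eqref{growth} and \eqref{tors}. Hence at least $q^{h-\dim\Delta_N}$ roots of $[\pi]_{\HH_y}$ satisfy $v_\gamma>0$. By Weierstrass preparation, the number of these roots is the Weierstrass degree $q^m$ of $[\pi]_{\FF}$. Therefore $\dim\Delta_N \geq h-m$. As $\FF \simeq H_m$ modulo some element of the maximal ideal of $\OO_\gamma$, prop \ref{bundles} shows that $\ker\theta = \phi(\Delta_N)$ and that this space has dimension $h-m$.

Let $E_0 \subset L_\gamma$ be the completed algebraic closure of $\KK_\gamma$. The law $\FF$ is defined over $\OO_{E_0}$. The first component of $\theta(\phi(\bar b_l))$ is in $E_0$, hence so are the others, by Weierstrass preparation. Since $\theta(\phi(\bar b_l)) \neq 0$, the valuation of $E_0$ is nontrivial. We can thus choose the isomorphism $\FF \simeq H_m$ over $\OO_{E_0}/\varpi'$, for some $\varpi' \in \mm_{E_0}$ dividing $\varpi$. Under the resulting identification, $\theta(\phi(\bar b_l)) \in H_m(\mm_{E_0^\flat})$.

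Let $E \subset L^\flat_\gamma$ be the completed algebraic closure of the field generated over $E_0^\flat$ by a basis of $\phi(\Delta_N)$. We have $\rk(E) \leq \rk(\KK_\gamma)+h-m$. By prop \ref{bundles}, $E$ contains the $\phi(\bar b_l)$. By prop \ref{generic}, we then have $\rk(E) \geq r+h-m$.
\end{proof}

\subsection{Construction of an Abhyankar point}

The point $y$ itself need not be an Abhyankar point, since the isogenies can contract some of the coordinates $S_j$ towards torsion points. We replace these coordinates by auxiliary ones.

The coefficient of $X^i$ in the logarithm of $\HH$ lies in $\pi^{-\lfloor \log_q i \rfloor}R^0$. Hence $\mathrm{Exp}(X) = \exp_{\HH}(\pi^2X)$ belongs to $\pi^2X+\pi^3X^2R^0\langle X \rangle$. At each point of $\DD$, it is an $\OO$-linear bijection from $\mm$ onto the set of points of valuation $>2$ of the formal module.

\begin{theo}
\label{coord}
After a change of the coordinates $S_j$ by an element of $\GL_f(\OO)$, there exist integers $0 \leq f' \leq f$ and $a \geq 0$, a vector $\ell \in (\ul{\mm})^f$, and a matrix $Q=(Q_{jl})_{f'<j \leq f,\, 1 \leq l \leq f}$ over $\ul{\OO}$ of rank $f-f'$, such that:
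\begin{enumerate}
\item $[\pi^a]_{\HH_y}(S_j(y)) = \mathrm{Exp}_y(\sum_l Q_{jl}\ell_l)$ for all $j>f'$;
\item $t=(u_1(y),\dots,u_{h-1}(y),S_1(y),\dots,S_{f'}(y),\ell_1,\dots,\ell_f)$ is an Abhyankar point.
\end{enumerate}
\end{theo}

\begin{proof}
We first choose the coordinates. Set $N_i=0$ for $i>h$. For $1 \leq i \leq n$, let $J_i$ be the $K$-vector space of those elements of $\ul{K}$ whose valuation is at least $N_i-M$ for some $M \in \NN$. If $\lambda \in K^f$, write
\[ \sum\nolimits_j \lambda_j\sigma_j = \sum\nolimits_i c_i(\lambda)e_i, \quad \text{with } c_i(\lambda) \in \ul{K}. \]
Let $\nu(\lambda)$ be the class, in the totally ordered group $\ul{\ZZ}/\ZZ$, of the minimum of the $v(c_i(\lambda))$ over the $i$ such that $c_i(\lambda) \notin J_i$. If there is no such $i$, let $\nu(\lambda)=+\infty$. Since $N_i \leq c+2$, either $\nu(\lambda)<0$ or $\nu(\lambda)=+\infty$. The function $\nu$ is invariant under $K^\times$, and $\nu(\lambda+\lambda') \geq \min(\nu(\lambda),\nu(\lambda'))$. The sets $\{\nu \geq \nu_0\}$ therefore form a finite chain of subspaces of $K^f$.

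After acting by $\GL_f(\OO)$, we can assume that the canonical basis is adapted to this chain. Let $\nu_j$ be the value of $\nu$ on the $j$th basis vector. A nontrivial linear combination of basis vectors with $\nu_j=\nu_0$ then has $\nu=\nu_0$. We number the basis so that $\nu_j=+\infty$ if and only if $j>f'$.

We now define $\ell$ and $Q$. For $1 \leq l \leq f$, the point $P(\pi^{c+3}e_{h+l})$ has valuation at least $\gamma_3>2$, so it is equal to $\mathrm{Exp}_y(\ell_l)$ for some $\ell_l \in \ul{\mm}$. If $j>f'$ and $a \in \NN$ is large enough, the definition of $\nu$ shows that
\[ \pi^a\sigma_j \equiv \sum\nolimits_l Q_{jl} \cdot \pi^{c+3}e_{h+l} \bmod \ker P, \quad \text{with } Q_{jl} \in \ul{\OO}. \]
Applying $P$ gives (1). The matrix $Q$ has rank $f-f'$ by (2) of lemma \ref{isog}.

It remains to prove (2). Let $\KK \subset L$ be the field generated by the values at $t$ of the power series over $\Ob$. We need to show that $\rk(\KK) \geq h+f'+f$.

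Consider first $N=0$. If $i \leq h$ and $N_i \sim 0$, then $P(\pi^{c+3}e_i)=0$. If $i>h$, then $P(\pi^{c+3}e_i) = \mathrm{Exp}_y(\ell_{i-h}) \in \KK$. Prop \ref{onescale} gives
\[ \rk(\KK_{\gamma_0}) \geq \#\{i \leq h : N_i \sim 0\}+f. \]

Consider next $N \ll 0$, and let $\nu_0$ be its class. Suppose that $\nu(\lambda)=\nu_0$. If $N_i \ll N$ or $N_i \sim N$, then $i \leq h$ and $c_i(\lambda) \in J_i$, for otherwise $\nu(\lambda)<\nu_0$. If $N \ll N_i$, then $v(c_i(\lambda))-N$ is bounded below by an integer, and it is an integer for at least one such $i$. Hence there is an $a' \in \NN$ such that for all $j$ with $\nu_j=\nu_0$,
\[ \pi^{a'}\sigma_j \equiv \pi^N b_j \bmod \ker P, \quad \text{with } b_j \in \bigoplus\nolimits_{N \ll N_i} \ul{\OO}e_i. \]
The same remark, applied to nontrivial linear combinations of the basis vectors with $\nu_j=\nu_0$, shows that the $\bar b_j$ are linearly independent. We have $P(\pi^N b_j) = [\pi^{a'}]_{\HH_y}(S_j(y)) \in \KK$. If $a'$ is large enough, we also have $P(\pi^N \cdot \pi^{a'}e_i)=0$ for all $i$ with $N_i \sim N$. These $\bar e_i$ and the $\bar b_j$ are together linearly independent modulo $\Delta_N$, and prop \ref{onescale} gives
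\[ \rk(\KK_{\gamma_N}) \geq \#\{i \leq h : N_i \sim N\}+\#\{j : \nu_j=\nu_0\}. \]

Distinct classes in $\ul{\ZZ}/\ZZ$ give distinct archimedean classes of $\gamma_N$. Summing over the class of $0$ and the negative classes that occur among the $N_i$ and the $\nu_j$, we get $\rk(\KK) \geq h+f'+f$ from \eqref{addrk}.
\end{proof}

\section{Nowhere density}
\label{secnd}

We now combine corollary \ref{abhpar} and theorem \ref{coord}, first for versal families of Barsotti--Tate modules and then for Shimura varieties.

\subsection{Versal families}

Let $\XX$ be a smooth separated scheme of finite type over $\Ob$, and let $\GG$ be a Barsotti--Tate $\OO$-module on $\XX$, of dimension one and of $\OO$-height $n$. As usual, $\OO$ acts on its Lie algebra through the structure map. We say that $\GG$ is \emph{versal} if, for every $\Ob$-algebra $D$ in which $\pi$ is nilpotent, every nilpotent ideal $I$ of $D$ and every $x \in \XX(D/I)$, the lifts of $x$ to $D$ correspond bijectively to the deformations of $\GG_x$ to $D$.

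In this case, an isomorphism $\GG_x \simeq \GG_0$ at a point $x \in \XX(k)$, for the appropriate $h$, identifies the residue disc of $x$ with $\DD$. Definition \ref{defisog} makes sense for two points of $\XX(\OO_C)$, and it is compatible with all such identifications.

\begin{theo}
\label{versal}
Let $\GG$ be versal, and let $Z$ be a closed subvariety of $\XX_C$ of dimension $<n-1$. The set $\Omega$ of those $z \in \XX(\OO_C)$ to which some point of $Z(C) \cap \XX(\OO_C)$ is isogenous is nowhere dense in $\XX(\OO_C)$.
\end{theo}

The next lemma puts the equations of $Z$ in the various residue discs into a single family.

\begin{lemm}
\label{igusa}
Let $(y_s)$ be a sequence in $Z(C) \cap \XX(\OO_C)$, such that the connected part of the special fiber of each $\GG_{y_s}$ has height $h$. There exist $A$, $W$ and a generic sequence $\xi$ as in \S\ref{secfam}, an element $\Phi \in \MM_{n-1}(W)$, and identifications of the residue discs of the $y_s$ with $\DD$, such that $\xi_s(\Phi) \neq 0$ and $\xi_s(\Phi)(y_s)=0$ for almost all $s$.
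\end{lemm}

\begin{proof}
Let $\Spec D$ be an open subset of $\XX$ that contains the reduction $\bar y_s$ of $y_s$ for almost all $s$. The elements of $D$ that vanish at $\bar y_s$ for almost all $s$ form a prime ideal $\mathfrak{p}$ containing $\pi$. It is finitely generated, so $\bar y_s \in \Spec(D/\mathfrak{p})$ for almost all $s$. After inverting an element of $D \setminus \mathfrak{p}$, we can assume that the connected part of $\GG$ has constant height $h$ on $\Spec(D/\mathfrak{p})$.

Let $A$ be the integral closure of $D/\mathfrak{p}$ in an algebraic closure of its fraction field, and extend $\bar y_s$ to a map $\xi_s : A \to k$. Every nonzero element of $A$ divides a nonzero element of $D/\mathfrak{p}$, so $\xi$ is generic. Since $A$ is perfect, $\GG_A$ is the product of its connected and \'etale parts. Both are trivialized by towers of finite \'etale covers (the Igusa towers, see \S IV.1 of \cite{HT01}), and all finite \'etale covers of $\Spec A$ are split. We can therefore fix an isomorphism $\GG_A \simeq \GG_0 \otimes_k A$.

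The universal deformation of $\GG_0$ now gives a deformation of $\GG_A$ to $W\dcroc{u,S}$. By versality, we get a map $D \to W\dcroc{u,S}$. Its composition with $\xi_s$ is the map $D \to R$ attached to the isomorphism $\GG_{\bar y_s} \simeq \GG_0$ given by $\xi_s$. We use it to identify the residue disc of $y_s$ with $\DD$.

Choose an element of $\OO_C \otimes_{\Ob} D$ that vanishes on $Z$, but on no irreducible component of $\Spec(C \otimes_{\Ob} D)$. It does not vanish identically on any residue disc, and we let $\Phi$ be its image in $\MM_{n-1}(W)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{versal}]
Suppose that $\Omega$ is dense in a nonempty open set. We can assume that this set is a ball with center $z^0$ inside a residue disc, which we identify with $\DD$. Choose large real numbers $\rho_1,\dots,\rho_{n-1}$ such that $1,\rho_1,\dots,\rho_{n-1}$ are linearly independent over $\QQ$. Prescribing large rational valuations for the coordinates of $z-z^0$ defines a nonempty open subset of the ball. Hence there are points $z_s \in \Omega$ such that the valuation of the $i$th coordinate of $z_s-z^0$ tends to $\rho_i$. The point $z=(z_s)$ is generic. Indeed, the completed algebraic closure of the field generated by its coordinates over $K$ in $L$ contains $C$, so its value group contains $1,\rho_1,\dots,\rho_{n-1}$.

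Choose $y_s \in Z(C) \cap \XX(\OO_C)$ isogenous to $z_s$, and apply lemma \ref{igusa}. We get $y \in \ul{\DD}$ and $\Phi \in \MM_{n-1}(W)$. We apply theorem \ref{coord} to $y$, and make the corresponding change of variables in $\Phi$.

Let $\mu$ be the endomorphism of $\MM_{n-1}(W)$ that sends $S_j$ to $[\pi^a]_{\HH}(S_j)$ for $j>f'$, and fixes the other variables. Since $[\pi^a]_{\HH}(X) \equiv X^{q^{ha}} \bmod (\pi,u)$, it makes $\MM_{n-1}(W)$ a finite free module over itself. Let $\Phi'$ be the norm of $\Phi$. Then $\Phi$ divides $\mu(\Phi')$. Moreover $\xi_s(\Phi')$ is the norm of the nonzero element $\xi_s(\Phi)$ of the domain $\MM_{n-1}(\Ob)$, so it is nonzero. Let $d=h-1+f'+f$. Using new variables $T_l$ and $Y_{jl}$, we define
\[ \Psi = \Phi'\Big(u,S_1,\dots,S_{f'},\big(\mathrm{Exp}(\textstyle\sum_l Y_{jl}T_l)\big)_{j>f'}\Big) \in \MM_d(W)\langle Y \rangle. \]
The substitution converges $\pi$-adically because $\mathrm{Exp} \in \pi^2R^0\langle X \rangle$.

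Since $Q_s$ has rank $f-f'$, the image of the map $\mm^d \to \DD$ given by this substitution at $Y=Q_s$ contains a neighborhood of the origin. The series $\xi_s(\Phi')$ does not vanish identically there, so $\Psi(Q_s) \neq 0$ for almost all $s$. On the other hand, (1) of theorem \ref{coord} shows that
\[ \Psi(Q_s)(\xi_s,t_s) = \xi_s(\mu(\Phi'))(y_s) = 0 \]
for almost all $s$. As $t$ is an Abhyankar point, this contradicts corollary \ref{abhpar}.
\end{proof}

\subsection{Harris--Taylor varieties}

We return to the notation of the introduction, and take $K=F_w$. Let $U_0$ be a sufficiently small level that is maximal at $p$. By \S III.4 of \cite{HT01}, $X_{U_0}$ has a smooth projective model over $\OO$, whose base change to $\Ob$ we call $\XX$. It carries an abelian scheme $\mathcal{A}$, up to prime-to-$p$ isogeny, with an action of an order of $B$ that is maximal at $p$. The completion of this order at $w$ is a matrix algebra, and a rank one idempotent cuts out in $\mathcal{A}[w^\infty]$ a Barsotti--Tate $\OO$-module $\GG$ of dimension one and $\OO$-height $n$. By the Serre--Tate theorem, deforming a point of $\XX$ is equivalent to deforming $\GG$ (ibid.), so that $\GG$ is versal.

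If $Z$ is a closed subvariety of $X_U$ over $C$, let $\operatorname{Isog}(Z) \subset X_U(C)$ be the set of points whose abelian variety is $B$-linearly isogenous to that of a point of $Z(C)$.

\begin{theo}
\label{shimura}
If $\dim Z<n-1$, then $\operatorname{Isog}(Z)$ is nowhere dense in $X_U(C)$, and so is the Hecke orbit of $Z$.
\end{theo}

\begin{proof}
Hecke correspondences preserve the $B$-linear isogeny class, so it is enough to prove the first statement. The two maps from $X_{U \cap U_0}$ to $X_U$ and to $X_{U_0}$ are finite \'etale and surjective, hence local homeomorphisms on $C$-points, and they preserve isogeny classes. By pulling $Z$ back along the first and pushing it forward along the second, we reduce to the case $U=U_0$. We then have $X_U(C)=\XX(\OO_C)$, as $\XX$ is projective.

If $z \in \operatorname{Isog}(Z)$, there is a point $y \in Z(C)$ and a $B$-linear isogeny $\mathcal{A}_z \to \mathcal{A}_y$ over $C$, which extends to $\OO_C$. Modulo a suitable nonzero $\varpi \in \mm$, both abelian schemes are base changes of their special fibers. The scheme of homomorphisms between two abelian varieties over $k$ is unramified, so the isogeny modulo $\varpi$ is also the base change of its special fiber. The induced isogeny $\GG_z \to \GG_y$ thus satisfies the condition of definition \ref{defisog}. Hence $\operatorname{Isog}(Z) \subset \Omega$, and we conclude by theorem \ref{versal}.
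\end{proof}

\begin{rema}
\label{limits}
The signature and the splitting at $w$ are used to ensure that $\GG$ has dimension one. This makes $P(\pi^N\mathbf{B})$ a disc, and it makes the formal group attached to each scale isoclinic. The second property is essential in prop \ref{bundles}: the automorphisms of $\mathsf{O}(1/m)$ do not depend on the base field, whereas those of a bundle with several slopes do. Our argument therefore does not apply as it stands to the Siegel modular varieties.
\end{rema}

\begin{thebibliography}{SW13}

\bibitem[A56]{A56} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem[BR22]{BR22} L. Berger and S. Rozensztajn, \emph{Decompletion of cyclotomic perfectoid fields in positive characteristic}, Ann. H. Lebesgue \textbf{5} (2022), 1261--1276.

\bibitem[C08]{C08} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. \textbf{12} (2008), 193--202.

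\bibitem[D74]{D74} V. G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. \textbf{94} (1974), 594--627.

\bibitem[FF18]{FF18} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[F25]{F25} Y. Fu, \emph{Towards a $p$-adic nowhere density conjecture of Hecke orbits}, arXiv:2506.06932.

\bibitem[F26a]{F26a} Y. Fu, \emph{Hecke orbits on globally Drinfeld-uniformized Shimura varieties are $p$-adically nowhere dense}, arXiv:2610.28869.

\bibitem[F26b]{F26b} Y. Fu, \emph{A rigid analytic curve can have a dense $p$-adic orbit}, arXiv:2610.12759.

\bibitem[HT01]{HT01} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. \textbf{151}, Princeton University Press, 2001.

\bibitem[MP12]{MP12} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206.

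\bibitem[S98]{S98} T. Scanlon, \emph{$p$-adic distance from torsion points of semi-abelian varieties}, J. Reine Angew. Math. \textbf{499} (1998), 225--236.

\bibitem[SW13]{SW13} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013), 145--237.

\bibitem[W16]{W16} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. \textbf{205} (2016), 459--526.

\end{thebibliography}

\end{document}
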